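\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\ft}{\mathsf t}
\newcommand{\convd}{\stackrel{d}{\longrightarrow}}

\begin{document}

\title[From weak to strong disorder]{Optimal paths in heavy-tailed random graphs:\\ the crossover from weak to strong disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

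\begin{abstract}
Put i.i.d.\ costs on the edges of a supercritical random graph with degree exponent $\tau\in(3,4)$, and let $s$ measure the strength of the disorder. Statistical physicists predicted that the number of edges on an optimal path is governed by the single parameter $s/n^{\eta}$, where $\eta=(\tau-3)/(\tau-1)$, whatever the law of the costs. Rigorous results have been limited to the two extremes: a fixed cost law, and the minimal spanning tree.

We prove the prediction for rank-$1$ inhomogeneous random graphs. If $1\ll s\ll n^\eta$, the number of edges is asymptotically normal, with mean asymptotic to $s\log(n/s^{1/\eta})$ and variance $s^2\log(n/s^{1/\eta})$. If $s/n^\eta$ has a limit in $(0,\infty]$, the tree of all optimal paths from a typical vertex, scaled by $n^{-\eta}$, converges in the Gromov-Hausdorff-Prokhorov topology. The limits form a new one-parameter family of random real trees, which ends at the scaling limit of the minimal spanning tree. The proofs need no power law, and they also cover $\tau\ge4$.
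\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Give each edge $e$ of a finite connected graph a cost $g(U_e)$, where the $U_e$ are independent and uniform on $[0,1]$ and $g$ is increasing. The \emph{optimal path} between two vertices is the path of least total cost, and its number of edges is the \emph{hopcount}. The standard example is $g(x)=e^{\beta x}$. For fixed $\beta$ this is ordinary first passage percolation, or weak disorder. As $\beta\to\infty$ on a fixed graph, the most expensive edge of a path dominates its cost, and optimal paths become paths of the minimal spanning tree (MST). This is strong disorder.

Braunstein, Buldyrev, Cohen, Havlin and Stanley \cite{BBCHS} predicted that the two regimes are far apart on a random graph with $n$ vertices and degree exponent $\tau>3$. The typical hopcount $H_n$ should be of order $\log n$ in weak disorder and of order $n^\eta$ in strong disorder, where
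\[
\eta=\frac{\tau-3}{\tau-1}\quad\text{if }\tau\in(3,4),\qquad\qquad \eta=\frac13\quad\text{if }\tau>4 .
\]
Later work \cite{SKBBHS,KBBHS,CLHS}, reviewed in \cite{Review}, extended this to a conjectured phase diagram. Let $p_c$ be the percolation threshold, and measure the strength of the disorder by
\begin{equation}\label{eq:s}
s=p_c\,(\log g)'(p_c).
\end{equation}
The conjecture is that the law of $H_n$ depends on the costs only through $s/n^\eta$ (see \cite[Equation (11)]{CLHS}), and that
\begin{equation}\label{eq:conj}
H_n\asymp
\begin{cases}
s\log(n^\eta/s),&\text{if }1\ll s\ll n^\eta,\\
n^\eta,&\text{if }s\gtrsim n^\eta .
\end{cases}
\end{equation}

Both ends of this diagram have been studied rigorously. For a fixed cost law and degrees of finite variance, Bhamidi, van der Hofstad and Hooghiemstra \cite{BHH} proved a central limit theorem for $H_n$. For the MST, the exponent $1/3$ and the scaling limit were obtained on the complete graph in \cite{ABR,ABGM}. The scaling limit was extended to random $3$-regular graphs in \cite{AS}, and the exponent to weights with a finite third moment in \cite{Saf}. For $\tau\in(3,4)$, Bhamidi and Sen \cite{BS} proved that the MST of a rank-$1$ random graph, scaled by $n^{-\eta}$, converges in the Gromov-Hausdorff topology. Their theorem determines the diameter. They left typical distances as a conjecture.

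Between the two ends, the closest work is that of Eckhoff, Goodman, van der Hofstad and Nardi \cite{EGHN1,EGHN2}. Following \cite{BH}, they treated the complete graph with $1\ll s\ll n^{1/3}$ and proved that $H_n$ is asymptotically normal with mean about $s\log(n/s^3)$. We know of no earlier theorem for heavy-tailed graphs with diverging finite $s$.

In this paper we prove the conjectured phase diagram for rank-$1$ random graphs. Below the scale $n^\eta$ we obtain a central limit theorem, which identifies the constant in the first line of \eqref{eq:conj}. At the scale $n^\eta$ we show that the whole tree of optimal paths has a scaling limit, which depends on the costs only through $\lim s/n^\eta$. Above that scale a typical optimal path is the MST path. This last case includes the convergence theorem of \cite{BS}, which we do not use, and the measured version of it conjectured there.

\subsection{Organization of the paper}
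Section \ref{sec:models} defines the model and Section \ref{sec:results} states the results. Sections \ref{sec:prelim} and \ref{sec:poisson} contain preliminaries. Section \ref{sec:explore} proves the estimates on balls that both regimes need. The two theorems are proved in Sections \ref{sec:clt} and \ref{sec:tree}, and Section \ref{sec:disc} lists what remains open. A renewal estimate is proved in Appendix \ref{sec:app}.

\section{Random graph models}\label{sec:models}

Let $w_1\ge\dots\ge w_n>0$ be vertex weights. Dependence on $n$ is usually suppressed. Put
\[
\ell=\sum_iw_i,\qquad S=\sum_iw_i^2,\qquad \nu=S/\ell .
\]
In the random graph $G_n$ on $[n]$, the edges $\{i,j\}$ are present independently with probability $1-\exp(-w_iw_j/\ell)$. Everything below also holds for the probabilities $1\wedge(w_iw_j/\ell)$. The percolation threshold is $p_c=1/\nu$. The weights enter our results through
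\begin{equation}\label{eq:psi}
\psi(z)=\frac1S\sum_iw_i^2\big(1-e^{-zw_i}\big)\qquad\text{and}\qquad N=\frac{\|w\|_2^2}{\|w\|_3^2}.
\end{equation}
The number $N$ plays the role of $n^\eta$.

\begin{ass}[Weights]\label{ass:w}
There are $c_0>0$ and $\gamma\in(0,1]$ such that, for all large $n$,
\begin{enumerate}[\upshape(i)]
\item $\ell\ge c_0n$, $\ S\le n/c_0$ and $\nu\ge1+c_0$;
\item $\psi(y)\ge c_0(y/z)^\gamma\psi(z)$ whenever $0<z\le y\le1$.
\end{enumerate}
\end{ass}

The main example is the \emph{heavy-tailed case}. Here $\tau\in(3,4)$, $\alpha=1/(\tau-1)$, $\liminf\nu>1$, and
\begin{equation}\label{eq:heavy}
w_i\asymp(n/i)^\alpha\ \text{ for }i\le n/2,\qquad n^{-\alpha}(n/S)^{1/2}w_i\to\theta_i^*\ \text{ for each }i .
\end{equation}
These are parts (i)--(iii) of \cite[Assumption 2.4]{BS}. Since $1-e^{-x}\asymp x\wedge1$, we get $\psi(z)\asymp z^{\tau-3}$ on $[n^{-\alpha},1]$ and $\psi(z)\asymp n^{3\alpha-1}z$ on $[0,n^{-\alpha}]$. So Assumption \ref{ass:w} holds with $\gamma=\tau-3$. By dominated convergence,
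\begin{equation}\label{eq:Nheavy}
N\sim\|\theta^*\|_3^{-2}\,n^\eta .
\end{equation}
Part (ii) of the assumption also holds if $\sum_iw_i^3=O(n)$, where $\psi(z)\asymp z$ and $N\asymp n^{1/3}$. It holds for $w_i\asymp(n/i)^{1/3}$ as well, that is, for $\tau=4$, where $N\asymp n^{1/3}(\log n)^{-2/3}$.

The edge $e$ of $G_n$ has cost $g(U_e)$, where $g=g_n:[0,1)\to[0,\infty)$ is continuous and strictly increasing. The next assumption makes \eqref{eq:s} precise. It is modelled on the conditions in \cite{EGHN2}.

\begin{ass}[Disorder]\label{ass:g}
There is a sequence $s=s_n\to\infty$ such that
\begin{enumerate}[\upshape(i)]
\item $\log g(y)-\log g(x)\ge c_0s(y-x)$ whenever $0<x<y<1$;
\item $g\big(p_c(1+x/s)\big)/g(p_c)\to e^x$ for every $x\in\R$.
\end{enumerate}
\end{ass}

Examples are $g(x)=e^{\beta x}$ with $s=\beta p_c$, the power law $g(x)=x^s$, and lognormal costs whose logarithm has diverging variance. These are the three broad families considered in \cite{CLHS}.

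Let $a,b$ be independent uniform vertices of the giant component of $G_n$, and let $H_n$ be the hopcount between them. Optimal paths are almost surely unique, so those starting at $a$ form a spanning tree $\cT_n$ of the giant. We root $\cT_n$ at $a$, give each edge length one, and put the uniform probability measure on its vertices.

\section{Main results}\label{sec:results}

Multiplying $g$ by a constant does not change optimal paths. We normalize $g$, and define $\bar s$, by
\begin{equation}\label{eq:norm}
\nu\int_0^1e^{-g(x)}\,dx=1,\qquad \frac1{\bar s}=\nu\int_0^1g(x)e^{-g(x)}\,dx .
\end{equation}
Then $\bar s/s\to1$ by Lemma \ref{lem:renewal}. For the costs $e^{\beta U}$, direct integration gives $\bar s=s(1+O(e^{-cs}))$.

\begin{thm}[Below the crossover]\label{thm:clt}
Let Assumptions \ref{ass:w} and \ref{ass:g} hold with $s/N\to0$. Define $v$ by $\psi(v)=1/s$, and put $L=\log(Sv^2/s)$. Then $L\to\infty$ and
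\[
\frac{H_n-\bar sL}{s\sqrt L}\convd\mathcal N(0,1).
\]
\end{thm}

\begin{thm}[At and above the crossover]\label{thm:tree}
Let Assumptions \ref{ass:w} and \ref{ass:g} hold with $s/N\to\sigma\in(0,\infty]$, and suppose that $w_i/\|w\|_3\to\theta_i\ge0$ for each $i$. There is a random compact rooted measured $\R$-tree $\cT^{\theta,\sigma}$, whose law depends only on $\theta=(\theta_i)$ and $\sigma$, such that
\begin{equation}\label{eq:ghp}
N^{-1}\cdot\cT_n\convd\cT^{\theta,\sigma}
\end{equation}
in the rooted Gromov-Hausdorff-Prokhorov topology. Moreover:
\begin{enumerate}[\upshape(a)]
\item The limiting measure has no atoms, and $H_n/N$ converges in distribution to a random variable $H^{\theta,\sigma}$ with values in $(0,\infty)$.
\item The MST of the giant, rooted at $a$ and scaled by $N^{-1}$, converges in the same sense to $\cT^{\theta,\infty}$. If $\sigma=\infty$, the optimal path from $a$ to $b$ equals the MST path with probability tending to one.
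\item The law of $\cT^{\theta,\sigma}$ is continuous in $\sigma\in(0,\infty]$.
\end{enumerate}
\end{thm}

In the heavy-tailed case the two theorems give \eqref{eq:conj} in the following sharp form.

\begin{cor}\label{cor}
In the heavy-tailed case \eqref{eq:heavy}, let Assumption \ref{ass:g} hold, and put $\theta=\theta^*/\|\theta^*\|_3$.
\begin{enumerate}[\upshape(a)]
\item If $s=o(n^\eta)$, then
\[
\frac{H_n-\bar s\log(n/s^{1/\eta})}{s\sqrt{\log(n/s^{1/\eta})}}\convd\mathcal N(0,1).
\]
\item If $\|\theta^*\|_3^2\,s/n^\eta\to\sigma\in(0,\infty]$, then $n^{-\eta}H_n\convd\|\theta^*\|_3^{-2}H^{\theta,\sigma}$.
\item The two regimes match: with $L_\sigma=\eta^{-1}\log(1/\sigma)$,
\[
\frac{H^{\theta,\sigma}-\sigma L_\sigma}{\sigma\sqrt{L_\sigma}}\convd\mathcal N(0,1)\qquad\text{as }\sigma\downarrow0 .
\]
\end{enumerate}
\end{cor}

By \eqref{eq:Nheavy}, the metric space $\|\theta^*\|_3^{-2}\cdot\cT^{\theta,\infty}$ is the tree of \cite[Theorem 3.1]{BS}. Theorem \ref{thm:tree} thus gives the convergence and the absence of atoms asserted in \cite[Conjecture 8.1]{BS}.

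\section{Definitions and preliminary results}\label{sec:prelim}

\subsection{Notation}
Positive constants $c,C$ do not depend on $n$ and may change from line to line. We write \emph{whp} for ``with probability tending to one'', and use $O_P$ and $o_P$ as usual. Paths are self-avoiding. The \emph{mass} of vertex $i$ is $x_i=w_i/S$. For $\cV\subseteq[n]$, put
\[
x(\cV)=\sum_{i\in\cV}x_i,\qquad D(\cV)=\frac1S\sum_{i\in\cV}w_i^2 .
\]

Assumption \ref{ass:w} gives $D(\{i:w_i>1/z\})\le2\psi(z)\le Cz^\gamma$, so the squared weights are uniformly integrable. It suffices to prove the theorems along subsequences. We may therefore assume that the empirical law of the weights converges together with its first two moments. By \cite{BJR}, the giant then has $(\zeta+o_P(1))n$ vertices for a constant $\zeta>0$, and the second largest component has $o_P(n)$ vertices. So choosing $a,b$ in the giant is asymptotically equivalent, in total variation, to choosing them in $[n]$ and conditioning them to be connected. The conditioning event has probability bounded below.

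\subsection{Convergence of metric spaces}
Compact rooted metric spaces with a probability measure form a complete separable space under the Gromov-Hausdorff-Prokhorov (GHP) distance \cite{ADH}. We use two standard facts. The first follows from completeness. For the second, see \cite[Theorem 6.1]{ALW}.
\begin{enumerate}[(M1)]
\item Suppose that $\mathcal X_{n,K}\convd\mathcal X_K$ for every $K$, and that for every $\delta>0$,
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\pr\big(d_{\rm GHP}(\mathcal X_n,\mathcal X_{n,K})>\delta\big)=0 .
\]
Then $\mathcal X_n$ and $\mathcal X_K$ converge in distribution to a common limit.
\item Consider random trees in which the distances among the root and any fixed number of sampled points converge in distribution. Suppose that, for each $\delta>0$, the measures of all balls of radius $\delta$ are bounded below uniformly in large $n$. Then the trees converge in distribution in the GHP topology.
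\end{enumerate}

\subsection{Some properties of $\psi$}
The function $\psi$ is increasing and concave, with $\psi(0)=0$ and $\psi\le1$. Define
\[
\bar X(z)=\sum_ix_i(1-e^{-zw_i})=\int_0^z(1-\psi),\qquad \pi(z)=\frac z{\bar X(z)},
\]
\[
V(z)=Sz^2\psi(z),\qquad z^\dagger=\frac z{V(z)},\qquad u_*=\frac1{\|w\|_3}.
\]
As we shall see, percolation with parameter $\pi(z)p_c$ has a giant of mass about $z$ when $V(z)$ is large. The critical window corresponds to $z\asymp u_*$.

The vertices with $w_i\ge c_0/2$ carry at least half of $\ell$, so $\psi(1)\ge c$ and $\bar X(1)\ge c$. Let $\bar\psi(z)=z^{-1}\int_0^z\psi$. Concavity and Assumption \ref{ass:w}(ii) give $\psi/2\le\bar\psi\le(1-c)\psi$ on $(0,1]$. Since $\pi=1/(1-\bar\psi)\le C$ and $z\bar\psi'=\psi-\bar\psi$, we obtain
\begin{equation}\label{eq:pi}
\pi(z)-1\asymp\psi(z),\qquad z\pi'(z)\asymp\psi(z),\qquad \pi(z)\big(1-\psi(z)\big)\le1-c\psi(z)\qquad(0<z\le1).
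\end{equation}
Using $u_*w_i\le1$ and concavity, we also have
\begin{equation}\label{eq:V}
Su_*^2=N,\qquad \tfrac12\le N\psi(u_*)=V(u_*)\le1,\qquad k^2\le V(kz)/V(z)\le k^3\quad(k\ge1).
\end{equation}
Finally $u_*\le Cn^{-1/3}$, so $N\ge cn^{\gamma/3}$.

\section{A Poisson version of the model}\label{sec:poisson}

For each pair $\{i,j\}$, take an independent Poisson process of rate $w_iw_j/S$ on $[0,\nu)$. A point $p$ of this process is an edge between $i$ and $j$, with \emph{level} $p$ and cost $Q(p)=g(p/\nu)$. Let $G(p)$ be the multigraph formed by the edges of level at most $p$. The critical level is $1$.

Only the lowest edge between two vertices matters. Put $r_{ij}=w_iw_j/\ell$. For one pair, the squared Hellinger distance between this model and either model of Section \ref{sec:models} is $O(r_{ij}^3)$. Since $\sum r_{ij}^3\le\nu^3/N^3\to0$, the models can be coupled to agree whp, as in \cite{Jan}. We use the Poisson model from now on.

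Let $F(t)$ be the Lebesgue measure of $\{p\in[0,\nu):Q(p)\le t\}$, with $F(\infty)=\nu$. It is continuous. Assumption \ref{ass:g}(i) gives
\begin{equation}\label{eq:Q}
Q(p)\le e^{-cs(p'-p)}Q(p')\quad(p<p'),\qquad\qquad \int_0^pQ\le\frac{CQ(p)}s,
\end{equation}
\begin{equation}\label{eq:F}
F(kt)\le F(t)+\frac{C\log k}s\qquad(t\ge0,\ k\ge1).
\end{equation}

We need two bounds on paths in $G(p)$. An \emph{$h$-arm} of $i$ is a path with $h$ edges that starts at $i$.

\begin{lem}\label{lem:arm}
Let $y\in(0,1]$, $M\ge1$, $p\le\nu\wedge(1+M\psi(y))$ and $h\ge1/\psi(y)$. Then $i$ has an $h$-arm in $G(p)$ with probability at most $CM^{1/\gamma}yw_i$.
\end{lem}

\begin{proof}
Put $q_1=p/\nu\le1$ and $q_{h+1}=p\bar X(q_h)$. This sequence is nonincreasing. The probability that $i$ has no $(h+1)$-arm is
\[
\E\exp\Big(-pw_i\sum_{j\ne i}x_j\one\{j\text{ has an $h$-arm avoiding }i\}\Big).
\]
By Jensen's inequality and induction, $i$ has an $h$-arm with probability at most $1-e^{-w_iq_h}$.

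It remains to show that $q_h\le y':=C_1M^{1/\gamma}y$ for a large constant $C_1$. We may assume $y'<1$. Then $\psi(y')\ge c_0C_1^\gamma M\psi(y)\ge4M\psi(y)$. For $q\in[y',1]$,
\[
p\bar X(q)\le q\big(1+\psi(q)/4\big)\big(1-\psi(q)/2\big)\le qe^{-\psi(q)/4}.
\]
So at most $4/\psi(2^ky')$ terms of the sequence lie in $[2^ky',2^{k+1}y')$. By Assumption \ref{ass:w}(ii), at most $C/\psi(y')$ terms are at least $y'$. This is less than $1/\psi(y)$ if $C_1$ is large.
\end{proof}

For $\cV\subseteq[n]$, summing over the paths $(i_0,\dots,i_k)$ of $G(p)$ inside $\cV$ gives
\begin{equation}\label{eq:paths}
\E\sum w_{i_0}w_{i_k}\le S\big(pD(\cV)\big)^k .
\end{equation}

\begin{lem}\label{lem:sub}
Fix $c_1>0$. Let $z\le1$ with $V(z)\ge2$, let $p\le\nu\wedge(1+\psi(z)/c_1)$, and suppose that $pD(\cV)\le1-c_1\psi(z)$. Consider the subgraph of $G(p)$ induced by $\cV$. The squared masses of its components have expected sum at most $Cz^2/V(z)$. With probability at least $1-C/V(z)$, none of its paths has more than $C\log V(z)/\psi(z)$ edges.
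\end{lem}

\begin{proof}
The first claim follows by summing \eqref{eq:paths} over $k$ and dividing by $S^2$. For the second, let $h=\lceil1/\psi(z)\rceil$. Count the paths with $k$ edges that can be extended disjointly by $h$ edges at both ends. By the BK inequality \cite{BK}, Lemma \ref{lem:arm} and \eqref{eq:paths}, their expected number is at most $Cz^2Se^{-c_1\psi(z)k}$. A path with $k+3h$ edges contains at least $h$ of them. So it exists with probability at most $CV(z)e^{-c_1\psi(z)k}$. Take $k=\lceil2\log V(z)/(c_1\psi(z))\rceil$.
\end{proof}

\section{The growth of balls}\label{sec:explore}

\subsection{The general strategy}
We grow the ball around a vertex and parametrize it by a \emph{pressure} $z$, which is close to its mass. By Sellke's construction for epidemics \cite{Sel}, the vertices join the ball at independent exponential pressures. So the mass, as a function of pressure, is the same process for every cost law, namely the one Aldous and Limic \cite{AL} used for the multiplicative coalescent. The costs enter only through a deterministic integral equation. From this equation we bound the levels of the edges in use at each pressure (Lemma \ref{lem:speed}). Lengths of optimal paths are then bounded by percolation estimates.

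For $y\ge u_*$ with $s\psi(y)$ large, this shows that an optimal path has about $1/\psi(y)$ edges at most before pressure $y^\dagger$, and, up to a logarithm, after pressure $y$. If $s\ll N$, the ball grows exponentially between pressures $v^\dagger$ and $v$, by the factor $v/v^\dagger=e^L$, and a renewal argument gives Theorem \ref{thm:clt}. If $s\gtrsim N$, we take $y$ to be a large multiple of $u_*$. Almost all of the optimal path then lies in one percolation component of the critical window, and this gives Theorem \ref{thm:tree}.

Growing balls from both endpoints, and splitting the growth into an invasion phase and a branching phase, follows \cite{BHH,EGHN1,EGHN2}. Working along a geometric progression of scales follows \cite{Luc,ABR,BS}. Approximating a tree by its part in the critical window follows \cite{ABGM,BS}.

\subsection{An exploration process}
In an \emph{exploration}, each reached vertex $j$ carries a level $p_j$, which is $0$ when $j$ is reached. Levels are raised continuously, by any rule based on what has been seen. When $p_j$ passes the level of an edge from $j$ to an unreached vertex, that vertex is reached. The \emph{pressure} is $\Lambda=\sum_jx_jp_j$.

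At any stopping time, the edges between unreached vertices, and the edges of level above $p_j$ from a reached $j$ to an unreached vertex, are Poisson with their original rates. We call these edges \emph{fresh}. An unreached vertex $i$ is reached at rate $w_i\,d\Lambda$. By a time change, there are independent exponential variables $\xi_i$ with rates $w_i$ such that $i$ is reached exactly when $\Lambda$ hits $\xi_i$. For the starting vertex we put $\xi=0$. Define
\[
X(z)=x(\{i:\xi_i\le z\}),\qquad R(z)=D(\{i:\xi_i>z\}).
\]

Let $T(i,j)$ be the cost of the optimal path from $i$ to $j$. \emph{Dijkstra's exploration} from $a$ gives vertex $j$ the level $F(t-T(a,j))$ at time $t$. We call $t-T(a,j)$ the \emph{age} of $j$. The reached set at time $t$ is the ball of radius $t$, and its mass is $X(\Lambda(t))$. Hence
\begin{equation}\label{eq:volterra}
\Lambda(t)=\int_0^\nu X\big(\Lambda(t-Q(p))\big)\one\{Q(p)\le t\}\,dp .
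\end{equation}
Note that $\Lambda\le\nu x([n])=1$. Let $\ft(z)\le\infty$ be the first time at which $\Lambda\ge z$.

\begin{lem}\label{lem:speed}
Let $z<z'$, $p\in[1,\nu)$ and $\Delta>0$. If $\ft(z)<\infty$ and $pX(r)\ge r+\Delta$ for all $r\in[z,z']$, then
\[
\ft(z')-\ft(z)\le Q(p)\Big(1+\frac{C(z'-z)}{s\Delta}\Big).
\]
\end{lem}

\begin{proof}
Let $t_1=\ft(z)+Q(p)$, and suppose that $t_1<t_2<\ft(z')$. For $t\in[t_1,t_2]$ and $q\le p$ we have $\Lambda(t-Q(q))\in[z,z']$. So \eqref{eq:volterra} gives
\[
\Delta\le\frac1p\int_0^p\big(\Lambda(t)-\Lambda(t-Q(q))\big)\,dq .
\]
Integrate over $t\in[t_1,t_2]$. For each $q$ the integral of the difference telescopes, and is at most $Q(q)(z'-z)$. By \eqref{eq:Q}, $\Delta(t_2-t_1)\le C(z'-z)Q(p)/s$.
\end{proof}

\subsection{Fluctuations of the mass}

\begin{lem}\label{lem:fluct}
For $\cD\subseteq[n]$, let $X_\cD(z)=\sum_{i\notin\cD}x_i\one\{\xi_i\le z\}$, where all these $\xi_i$ are exponential. For all $y,z>0$,
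\[
\E\sup_{r\le z}|X_\cD(r)-r|\le Cz\Big(D(\cD)+\psi(z)+\psi(y)\big(1+\sqrt{y^\dagger/z}\big)\Big).
\]
\end{lem}

\begin{proof}
The compensator of $X_\cD$ is $\sum_{i\notin\cD}x_iw_i(r\wedge\xi_i)$. It falls short of $r$ by an increasing amount, whose mean at $z$ is at most $z(D(\cD)+\psi(z))$. In the martingale part, the vertices with $w_i>1/y$ contribute at most $2zD(\{w_i>1/y\})\le4z\psi(y)$ in expected total variation. The others contribute a martingale of variance at most
\[
zS^{-2}\sum_{w_i\le1/y}w_i^3\le\frac{2z\psi(y)}{Sy}=2zy^\dagger\psi(y)^2 .
\]
Apply Doob's inequality.
\end{proof}

\begin{lem}\label{lem:conc}
Let $y\le1$ with $V(y)\to\infty$, and let the starting vertex, if any, have weight $O_P(1)$. Uniformly in $z\in[y,1]$,
\[
\sup_{r\le z}|X(r)-\bar X(r)|=o_P\big(z\psi(z)\big),\qquad R(z)=1-(1+o_P(1))\psi(z).
\]
\end{lem}

\begin{proof}
The starting vertex changes $X$ and $R$ by $O_P(1/S)=o_P(y\psi(y))$, so we ignore it. We have $\E R(z)=1-\psi(z)$. Since $x^2e^{-x}\le1$,
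\[
\operatorname{Var}R(z)\le\frac{\psi(z)}{Sz^2}=\frac{\psi(z)^2}{V(z)}.
\]
The process $X(z)-\int_0^zR$ is a martingale with variance $\psi(z)/S$. By Doob's inequality and Assumption \ref{ass:w}(ii), the $L^2$ norm of $\sup_{r\le z}|X(r)-\bar X(r)|$ is at most
\[
2\sqrt{\psi(z)/S}+\int_0^z\sqrt{\psi(r)/S}\,\frac{dr}r\le\frac{Cz\psi(z)}{\sqrt{V(z)}}.
\]
Apply Chebyshev's inequality on the grid $z=(1+\delta)^ky\wedge1$, over which $\sum1/V(z)\to0$. Between grid points, use monotonicity and $\psi((1+\delta)z)\le(1+\delta)\psi(z)$. Then let $\delta\downarrow0$.
\end{proof}

\subsection{Two small balls}\label{sec:small}
Fix $K\ge1$. Let $y=y_n\le1$ satisfy $s\psi(y)\ge1$ and $V(y)\to\infty$, and put $u=Ky^\dagger$. Here $a,b$ are independent and uniform in $[n]$.

Run Dijkstra's exploration from $a$ until time $t_a=\ft(u)\le\infty$, and let $A$ be the reached set. Since $\E|A|\le1+\ell u=o(n)$, whp $b\notin A$. In that case delete $A$, and define $t_b$ and $B$ in the same way from $b$. For $j$ in $A$ or $B$, let $\alpha_j\le\infty$ and $p_j=F(\alpha_j)$ be its age and level when its exploration stops. The \emph{height} of $A$ or $B$ is the height of the tree of optimal paths found in it.

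\begin{prop}\label{prop:small}
Each of the sets $E=A,B$ has height $O_P(1/\psi(y))$ and satisfies
\[
x(E)=O_P(u),\qquad D(E)=O_P\big(\psi(u)+1/S\big),\qquad \sum_{j\in E}x_j|p_j-1|=O_P\big(u\psi(y)\big).
\]
\end{prop}

\begin{proof}
A uniform vertex has weight $O_P(1)$, so the bounds on $x(E)$ and $D(E)$ follow by taking means. In particular $D(A)=O_P(\psi(y))$. To treat both sets at once, we condition on a starting vertex of bounded weight and on a deleted set with $D\le C\psi(y)$. Constants may depend on these bounds and on $K$.

Let $k_*$ be the largest $k$ with $2^ky\le1$. For $0\le k\le k_*$, put
\[
y_k=2^ky,\qquad z_k=Ky_k^\dagger,\qquad \eps_k=\psi(y_k).
\]
Then $z_0=u$, $\ 2\le z_k/z_{k+1}\le4$, $\ z_k\eps_k=2^{-k}u\psi(y)$ and $z_{k_*}\asymp1/S$. Only $O_P(1)$ vertices have $\xi_j\le z_{k_*}$. For $k<k_*$, \emph{block} $k$ consists of the reached vertices with $z_{k+1}<\xi_j\le z_k$.

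\emph{Levels.} Lemma \ref{lem:fluct} gives $\E\sup_{z\le z_k}|X(z)-z|\le Cz_k\eps_k$. So, with probability at least $1-C/M$,
\begin{equation}\label{eq:good}
\sup_{z\le z_k}|X(z)-z|\le M(k+1)^2z_k\eps_k\qquad\text{for all }k\le k_* .
\end{equation}
Fix $M\ge1$, assume \eqref{eq:good}, and let constants depend on $M$. With $\delta_k=4M(k+1)^2\eps_k$, we have $X(z)\ge(1-\delta_k)z$ on $[z_{k+1},z_k]$. Suppose first that $4\delta_k<1\wedge(\nu-1)$. Then $(1+4\delta_k)X(z)\ge z+2\delta_kz_{k+1}$ on this interval. Since $s\delta_k\ge1$, Lemma \ref{lem:speed} shows that the pressure crosses the interval within time $CQ(1+4\delta_k)$. The same applies to the later blocks, because $\delta_k$ increases with $k$. So every vertex of block $k$ has age at most $C(k+1)Q(1+4\delta_k)$. By \eqref{eq:F}, its level is at most
\[
P_k=\nu\wedge\big(1+C(k+1)^2\eps_k\big).
\]
If $4\delta_k\ge1\wedge(\nu-1)$, this bound is trivial for large $C$. Therefore
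\[
\sum_{j\in E}x_j(p_j-1)^+\le\nu X(z_{k_*})+C\sum_k(k+1)^2\eps_kX(z_k),
\]
and the right side has mean $O(u\psi(y))$. Also $\sum_{j\in E}x_j(1-p_j)=X(\Lambda)-\Lambda$ with $\Lambda\le u$, which is $O(u\psi(y))$ by \eqref{eq:good}. This proves the bound on $\sum x_j|p_j-1|$.

\emph{Height.} Let $h_k=\lceil1/\eps_k\rceil$. Call a vertex $j$ of block $k$ \emph{deep} if it has an $h_k$-arm in $G(P_k)$ whose other vertices are unreached at the moment $j$ is reached. All the edges involved are fresh at that moment. By Lemma \ref{lem:arm} and $\pr(\xi_j\le z_k)\le w_jz_k$, the expected number of deep vertices in block $k$ is at most
\[
C(k+1)^{2/\gamma}y_kz_kS\le C(k+1)^{2/\gamma}/\eps_k .
\]
On an optimal path from the starting vertex, the vertices of block $k$ are consecutive. On the event \eqref{eq:good}, the edges between them have level at most $P_k$. So all but the last $h_k$ of them are deep. Summing over $k$, and using $\eps_k\ge c2^{\gamma k}\psi(y)$, proves the bound on the height.
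\end{proof}

Call $A$ and $B$ \emph{$r$-separated} if no edge between any $i\in A$ and $j\in B$ has cost at most $\alpha_i+\alpha_j+r$. By \eqref{eq:F}, $F(\alpha_i+\alpha_j+r)\le\max(p_i,p_j,F(r))+C/s$. Given the two explorations, the expected number of such edges is therefore
\begin{equation}\label{eq:sep}
S\sum_{i\in A,\,j\in B}x_ix_j\big(F(\alpha_i+\alpha_j+r)-p_i\big)=O_P\bigg(\frac1{V(y)}\Big(1+\frac{(F(r)-1)^+}{\psi(y)}\Big)\bigg),
\end{equation}
where we used $Su^2\psi(y)=K^2/V(y)$.

In particular, $A$ and $B$ are $0$-separated whp. On this event no path from $b$ of cost at most $t_b$ enters $A$, so $B$ and $t_b$ are unchanged when $A$ is restored. If $t_a$ or $t_b$ is infinite, then $a$ and $b$ are not connected. If both are finite, then
\begin{equation}\label{eq:apart}
T(a,b)>t_a+t_b ,
\end{equation}
since otherwise the optimal path would pass from $A$ to $B$ along a forbidden edge.

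\subsection{Distances outside a large ball}

\begin{prop}\label{prop:late}
Let $y\le1$ with $V(y)\to\infty$ and $s\psi(y)\to\infty$. In Dijkstra's exploration from a uniform vertex $a$, whp every optimal path from $a$ contains at most $C\log V(y)/\psi(y)$ vertices $j$ with $\xi_j>y$.
\end{prop}

\begin{proof}
Fix a small $\delta>0$. Cover $(y,1]$ by intervals $(z,z']$, where $z=(1+\delta)^ky$ and $z'=(1+\delta)z\wedge1$. For such an interval put $p=\pi(z')+\delta\psi(z)$. By Lemma \ref{lem:conc}, whp the following bounds hold for all the intervals:
\[
pX(r)\ge r+c\delta z\psi(z)\quad(z\le r\le z'),\qquad R(z)\le1-(1-\delta)\psi(z).
\]
If $p<\nu$ and $\ft(z)<\infty$, Lemma \ref{lem:speed} gives $\ft(z')-\ft(z)\le2Q(p)$. By \eqref{eq:F} and \eqref{eq:pi}, an edge of an optimal path whose two ends have $\xi\in(z,z']$ then has level at most
\[
P=\nu\wedge\big(\pi(z)+C\delta\psi(z)\big).
\]
This is trivially true if $p\ge\nu$. By \eqref{eq:pi}, $PR(z)\le1-c\psi(z)$ if $\delta$ is small enough. The graph on the vertices unreached at time $\ft(z)$ is fresh. By Lemma \ref{lem:sub}, outside an event of probability $C/V(z)$, every optimal path has at most $C\log V(z)/\psi(z)$ vertices with $\xi\in(z,z']$. Sum over the intervals, using \eqref{eq:V} and Assumption \ref{ass:w}(ii).
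\end{proof}

\section{Proof of Theorem \ref{thm:clt}}\label{sec:clt}

Since $1\ll s\ll N$, we have $v\to0$ and $v/u_*\to\infty$. Hence $e^L=V(v)\to\infty$. Note also that $v^\dagger=s/(Sv)=ve^{-L}$. Taking $y=v/\sqrt k$ in Lemma \ref{lem:fluct} gives
\begin{equation}\label{eq:fl}
\E\sup_{r\le z}|X_\cD(r)-r|\le Cz\big(D(\cD)+\psi(z)+k^{-\gamma/4}/s\big)\qquad\text{for }z=kv^\dagger,\ k\ge1 .
\end{equation}

By \eqref{eq:norm}, $\Gamma(dt)=e^{-t}F(dt)$ is a probability measure with mean $1/\bar s$. Let $\Phi$ be the standard normal distribution function, and put $k_x=\bar sL+xs\sqrt L$. The next lemma is proved in Appendix \ref{sec:app}.

\begin{lem}\label{lem:renewal}
$Q(1)$ converges to a positive constant, $\bar s/s\to1$, and $\sum_{k\ge0}\Gamma^{*k}([t,t+1])\le Cs$ for all $t$. If $t_n=L+O(1)$, then for every bounded interval $I$ and every $x\in(-\infty,\infty]$,
\[
\frac1s\sum_{k\le k_x}\Gamma^{*k}(t_n+I)\to|I|\,\Phi(x).
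\]
\end{lem}

We write $F*f(t)=\int_{[0,t]}f(t-r)F(dr)$ and $\cU=\sum_{k\ge0}F^{*k}$. Then $\cU(dt)=e^t\sum_k\Gamma^{*k}(dt)$, and so $\cU([0,t])\le Cse^t$.

\subsection{The two starting balls}
Take $a,b$ uniform in $[n]$, and construct $A$ and $B$ as in Section \ref{sec:small}, with $y=v$ and a large fixed $K$. Thus $u=Kv^\dagger$. In this section, constants that depend on $K$ are written $C_K$. Let $\cE$ be the event that $b\notin A$ and $t_a,t_b<\infty$. We have seen that $\pr(a\text{ is connected to }b,\ \cE^c)\to0$. Proposition \ref{prop:small} gives
\begin{equation}\label{eq:DAB}
sD(A\cup B)=O_P(e^{-\gamma L}).
\end{equation}
When $t_a<\infty$, define
\[
J_a(t)=\sum_{i\in A}x_i\big(F(\alpha_i+t)-F(\alpha_i)\big),\qquad Y_a=\int_0^\infty e^{-t}J_a(dt),\qquad \mu_a(dt)=\frac{e^{-t}J_a(dt)}{Y_a}.
\]
Define $J_b,Y_b,\mu_b$ in the same way. By \eqref{eq:F},
\[
J_a(1)\le\sum_{i\in A}x_i\big(|p_i-1|+C/s\big),\qquad J_a(k+1)-J_a(k)\le Cx(A)/s\quad(k\ge1).
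\]
Both bounds are $O_P(u/s)$. Hence $Y_a=O_P(u/s)$, and $Y_a\mu_a([k,\infty))=O_P(u/s)e^{-k}$ uniformly in $k$.

We also need a lower bound on $Y_a$. Continue the exploration for a further time $t$. Let $W(t)$ be the newly reached mass and $\Lambda^\circ(t)$ the added pressure. Then
\begin{equation}\label{eq:new}
\Lambda^\circ=J_a+F*W .
\end{equation}
The compensator of $W$ is at most $\Lambda^\circ$. Iterating \eqref{eq:new} shows that the conditional mean of $\Lambda^\circ(t)$ is at most
\begin{equation}\label{eq:mean}
\bar W(t):=\cU*J_a(t)\le C_2sY_ae^t ,
\end{equation}
for a constant $C_2\ge1$. On the other hand, by \eqref{eq:fl}, with probability at least $1-CK^{-\gamma/4}-o(1)$ we have $X(z)\ge z-u/s$ for all $z\le2u$. Lemma \ref{lem:speed}, with $p=1+3/s$ and $\Delta=u/s$, then gives $\Lambda^\circ(C)\ge u$. Comparing with \eqref{eq:mean} by Markov's inequality,
\[
\pr\big(t_a<\infty,\ sY_a<u/\sqrt K\big)\le CK^{-\gamma/4}+o(1).
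\]
By \eqref{eq:DAB}, the same argument applies to $Y_b$.

Put $t_0=-\log(SsY_aY_b)$, and note that $Ss(v^\dagger/s)^2=e^{-L}$. We have shown that there is an event $\cE'\subseteq\cE$, determined by the two explorations, with $\pr(\cE\setminus\cE')\le CK^{-\gamma/4}+o(1)$, on which
\begin{equation}\label{eq:E'}
\begin{gathered}
sY_a\wedge sY_b\ge\sqrt K\,v^\dagger,\qquad |t_0-L|\le C_K,\qquad sD(A\cup B)\le C_Ke^{-\gamma L},\\
\mu_a([k,\infty))+\mu_b([k,\infty))\le C_Ke^{-k}\quad(k\ge0).
\end{gathered}
\end{equation}
By Proposition \ref{prop:small}, we may also require that both heights are at most $C_Ks$. Since $F(2L)\le1+C(\log L)/s$, by \eqref{eq:sep} we may require that $A$ and $B$ are $2L$-separated with conditional probability $1-o(1)$. For the rest of the section we condition on the two explorations, and all estimates are uniform on $\cE'$.

\subsection{The cheapest connection}
A \emph{$k$-connection} is a path from some $i\in A$ to some $j\in B$ with $k+1$ inner vertices, all outside $A\cup B$. Its \emph{excess} is its cost minus $\alpha_i+\alpha_j$. Let $T'$ be the least excess of a connection, and let $\kappa$ be the value of $k$ for that connection. If $A$ and $B$ are $2L$-separated and $T'\le2L$, the optimal path from $a$ to $b$ consists of this connection and one path in each ball. In that case
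\begin{equation}\label{eq:Hk}
|H_n-\kappa|\le C_Ks .
\end{equation}

Summing over the inner vertices shows that the intensity of the excesses of $k$-connections is at most
\[
m_k(dt)=S\,(J_a*F^{*k}*J_b)(dt)=s^{-1}e^{t-t_0}\,(\mu_a*\mu_b*\Gamma^{*k})(dt).
\]
Let $m(t)=\sum_km_k([0,t])$. Lemma \ref{lem:renewal} and \eqref{eq:E'} give, for every $r\in\R$,
\begin{equation}\label{eq:m}
m(t_0+r)\to e^r,\qquad \sum_{k\le k_x}m_k([0,t_0+r])\to\Phi(x)e^r .
\end{equation}
The next lemma says that this first moment is sharp.

\begin{lem}\label{lem:tail}
Fix $M\ge1$, and let $K\ge(C_2M)^2$. For $t\le t_0+\log M$,
\[
\pr(T'\ge t)\le e^{-m(t)}+\eps e^{t-t_0},\qquad\text{where }\eps=CMK^{-\gamma/8}+o(1).
\]
\end{lem}

\begin{proof}
Continue the exploration from $A$ with $B$ deleted. Then \eqref{eq:new} holds, and $W=X_{A\cup B}(\Lambda^\circ)$ for new exponential variables. The edges from $B$ to the vertices outside $A\cup B$ remain fresh. Hence
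\begin{equation}\label{eq:cox}
\pr(T'>t)=\E\exp\Big(-S\int_0^tW(t-r)\,J_b(dr)\Big).
\end{equation}
If $W$ is replaced by $\bar W$, the exponent becomes $-m(t)$. So we must bound $(\bar W-W)^+$.

Let $z(t)=C_2sY_ae^t\ge\bar W(t)$ and $f(t)=\sup_{r\le z(t)}|X_{A\cup B}(r)-r|$. Since $X_{A\cup B}$ is increasing, $W\ge(\bar W\wedge\Lambda^\circ)-f$. Moreover $\bar W-\Lambda^\circ=F*(\bar W-W)$. Therefore $(\bar W-W)^+\le f+F*(\bar W-W)^+$, and iteration gives
\[
(\bar W-W)^+\le\cU*f .
\]
By \eqref{eq:E'}, $\sqrt Ke^tv^\dagger\le z(t)\le C_2e^{t-t_0}v/\sqrt K\le v$. So \eqref{eq:fl} and Assumption \ref{ass:w}(ii) yield
\[
\E f(t)\le\frac{Cz(t)}s\Big(C_Ke^{-\gamma L}+K^{-\gamma/2}e^{\gamma(t-t_0)}+K^{-\gamma/8}e^{-\gamma t/4}\Big).
\]
The measure $e^{-r}\cU(dr)$ gives mass at most $Cs$ to each unit interval, and $t=O(L)$. Summing over unit intervals gives $\E(\bar W-W)^+(t)\le\eps sY_ae^t$. Insert this in \eqref{eq:cox}, using $e^{-x}\le e^{-m}+(m-x)^+$ for $m,x\ge0$. Continuity of $m$ lets us replace $T'>t$ by $T'\ge t$.
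\end{proof}

\subsection{Completing the proof}
Adding edges can only decrease $T'$. So if a connection of excess $t$ is added to the Poisson process, it is the cheapest one with probability at most $\pr(T'\ge t)$. The multivariate Mecke formula \cite[Theorem 4.4]{LP} gives, for any set $\mathcal K$ of integers,
\[
\pr\big(T'\le t_0+\log M,\ \kappa\in\mathcal K\big)\le\sum_{k\in\mathcal K}\int_0^{t_0+\log M}\pr(T'\ge t)\,m_k(dt).
\]
Apply Lemma \ref{lem:tail} and \eqref{eq:m}, and use $\int_\R e^{-e^r}e^r\,dr=1$. We obtain
\begin{align*}
\pr\big(T'\le t_0+\log M,\ \kappa\le k_x\big)&\le\Phi(x)+\eps M^2+o(1),\\
\pr\big(T'\le t_0+\log M,\ \kappa>k_x\big)&\le1-\Phi(x)+\eps M^2+o(1),\\
\pr\big(T'>t_0+\log M\big)&\le e^{-M}+\eps M+o(1).
\end{align*}
The three probabilities sum to one, so the first is within $e^{-M}+2\eps M^2+o(1)$ of $\Phi(x)$.

Now remove the conditioning and use \eqref{eq:Hk}, where $C_Ks=o(s\sqrt L)$. Up to errors that vanish as $n\to\infty$, then $K\to\infty$, and then $M\to\infty$, the vertices $a,b$ are connected with probability $\pr(\cE)$, and are connected with $H_n\le k_x$ with probability $\Phi(x)\pr(\cE)$. The first probability is bounded below, so the theorem follows. \qed

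\section{Proof of Theorem \ref{thm:tree}}\label{sec:tree}

In this section $s\ge cN$. For $K\ge1$, put
\[
y_0=Ku_*,\qquad p=\pi(y_0).
\]
Let $\cC$ be the component of $G(p)$ of largest mass, with ties broken by a fixed order, and let $\mu_\cC$ be its normalized mass measure. Let $\cT_{n,K}$ be the tree of optimal paths of the graph $\cC$ from a root sampled from $\mu_\cC$, equipped with $\mu_\cC$. We shall verify (M1) for these trees.

In Sections \ref{sec:comp}--\ref{sec:approx}, $K=K_n$ is an arbitrary sequence with $K\to\infty$ and $K\le\log n$. A probability that tends to zero along every such sequence also tends to zero when $n\to\infty$ first and $K\to\infty$ afterwards. Note that $y_0\to0$ and that
\begin{equation}\label{eq:y0}
\psi(y_0)\ge cK^\gamma/N,\qquad \log V(y_0)/\psi(y_0)=o(N).
\end{equation}
We also put $y=\sqrt K\,u_*$ and $\rho=Q(p)/K^2$.

\subsection{The component $\cC$}\label{sec:comp}
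Fix a small $\delta>0$, and put $y_\pm=(1\pm\delta)y_0$. We have $p\bar X(z)-z=(\pi(y_0)-\pi(z))\bar X(z)$. By \eqref{eq:pi} and Lemma \ref{lem:conc}, in any exploration we have whp
\begin{equation}\label{eq:drift}
pX(z)>z\ \text{ on }[y,y_-],\qquad pX(y_+)\le y_+-c\delta y_0\psi(y_0),\qquad pR(y_-)\le1-c\psi(y_0).
\end{equation}
By the last bound, Lemma \ref{lem:sub} applies to the vertices that are unreached at pressure $y_-$.

\begin{lem}\label{lem:C}
\begin{enumerate}[\upshape(a)]
\item $x(\cC)=(1+o_P(1))y_0$ and $|\cC|=o_P(n)$. The largest mass of any other component of $G(p)$ is $o_P(y_0)$.
\item The longest path of $G(p)$ outside $\cC$ has $o_P(N)$ edges.
\item Two independent samples from $\mu_\cC$ are whp joined in $\cC$ by a path of cost at most $\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Explore $G(p)$ by raising the levels of reached vertices to $p$, one vertex at a time. Whenever no level remains to be raised, add pressure by hand until a new vertex is reached. This is the exploration of \cite{AL}. If $z_{\rm ext}$ is the pressure added by hand so far, the total pressure $z$ satisfies $z\le z_{\rm ext}+pX(z)$, with equality exactly when no component is being explored.

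By \eqref{eq:drift}, one component $\cC^*$ is being explored throughout $[y,y_-]$. During its exploration,
\[
z_{\rm ext}\le\sup_{z\le y}\big(z-pX(z)\big)=o_P(y\psi(y)).
\]
So it is completed before pressure $y_+$, again by \eqref{eq:drift}. Hence
\begin{equation}\label{eq:sandwich}
\{i:y<\xi_i\le y_-\}\subseteq\cC^*\subseteq\{i:\xi_i\le y_+\}.
\end{equation}
The earlier components have total mass at most $X(y)=o_P(y_0)$. The largest later one has mass $o_P(y_0)$ by Lemma \ref{lem:sub}. So $\cC^*=\cC$ whp. Since $\delta$ can be taken arbitrarily small, (a) follows.

(b) By \eqref{eq:sandwich}, $D([n]\setminus\cC)\le R(y_-)+1-R(y)$, and $1-R(y)=o_P(\psi(y_0))$. So whp $pD([n]\setminus\cC)\le1-c\psi(y_0)$. Given the vertex set of $\cC$, the graph on its complement is $G(p)$ conditioned on a decreasing event. By Harris's inequality it is dominated by the unconditioned graph. Now apply Lemma \ref{lem:sub} and \eqref{eq:y0}.

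(c) Let $p'=\pi((1-K^{-\gamma/2})y_0)$. By (a), applied to $p$ and to $p'$, the component of $G(p')$ of largest mass is whp contained in $\cC$ and contains both samples. Let $h=\lceil1/\psi(y_0)\rceil$. On any path of $G(p')$, all but $2h$ vertices have two edge-disjoint $h$-arms. By Lemma \ref{lem:arm} and the BK inequality, the expected number of such vertices is at most $CSy_0^2=CK^2N$. So every path of $G(p')$ has $O_P(K^2N)$ edges.

Choose a path of $G(p')$ between the samples without looking at the levels, which are uniform on $[0,p']$. By \eqref{eq:Q}, its cost is $O_P(K^2NQ(p')/s)=O_P(K^2Q(p'))$. Finally, $s(p-p')\ge cK^{\gamma/2}$ by \eqref{eq:pi} and \eqref{eq:y0}. So $Q(p')\le\exp(-cK^{\gamma/2})Q(p)$, and the cost is $o_P(\rho)$.
\end{proof}

\subsection{How optimal paths enter $\cC$}
An \emph{entering edge} is an edge between a vertex $j\notin\cC$ and $\cC$. Given $G(p)$, the levels of the entering edges at $j$ form a Poisson process of rate $w_jx(\cC)$ on $(p,\nu)$. Their endpoints in $\cC$ are i.i.d.\ with law $\mu_\cC$, and are independent of all the remaining randomness.

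Let $T^\circ$ denote optimal costs in the graph with the vertices of $\cC$ deleted. For $z\notin\cC$, the \emph{arrival time} from $z$ of an entering edge at $j$ is $T^\circ(z,j)$ plus the cost of the edge. Let $e(z)$ be the entering edge with the least arrival time, let $\hat T(z)$ be that time, and let $z'$ be its endpoint in $\cC$. Neither $e(z)$ nor the vertex set of the giant depends on the endpoints in $\cC$.

\begin{prop}\label{prop:entry}
For independent uniform vertices $a,b$ of the giant, the following hold whp.
\begin{enumerate}[\upshape(a)]
\item $a\notin\cC$, the edge $e(a)$ exists, and the ball of radius $\hat T(a)$ around $a$ has height $o(N)$.
\item No other entering edge has arrival time from $a$ at most $\hat T(a)+\rho$.
\item $e(a)\ne e(b)$. The optimal path from $a$ to $b$ follows the optimal path from $a$ to $a'$, then the optimal path of $\cC$ from $a'$ to $b'$, and then the optimal path from $b'$ to $b$. The middle part costs at most $\rho$.
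\end{enumerate}
\end{prop}

\begin{proof}
We take $a,b$ uniform in $[n]$ and work on the event that both lie in the giant. By Lemma \ref{lem:C}(a), whp neither lies in $\cC$. Construct $A,B$ as in Section \ref{sec:small}, with $u=y^\dagger=o(u_*)$. Whp $t_a$ and $t_b$ are finite, and the heights are $O_P(1/\psi(y))=o_P(N)$.

(a) It suffices to show that $A$ meets $\cC$ whp, since then $\hat T(a)\le t_a$. After time $t_a$, continue the exploration by raising all levels to at least $p$. This reaches only vertices joined to $A$ in $G(p)$, and it stops at a pressure $z\ge u$ with $z\ge pX(z)$.

Apply Lemma \ref{lem:fluct} at the $O(\log K)$ dyadic scales between $u$ and $y$, and use $p-1\ge c\psi(y_0)$. This shows that $pX(z)>z$ on $[u,y]$, except with probability $O(\psi(y)\log K/\psi(y_0))+o(1)=o(1)$. Together with \eqref{eq:drift}, it follows that the pressure exceeds $y_-$. By Lemma \ref{lem:sub}, the vertices unreached at pressure $y_-$ contain no connected subgraph of $G(p)$ of mass $y_0/2$ or more. So some vertex of $\cC$ is reached, and $\cC$ meets $A$.

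(b) Condition on $a$, $b$, $G(p)$ and all edges with no endpoint in $\cC$, and assume $x(\cC)\le2y_0$. The arrival times from $a$ form a Poisson process with mean function
\[
I(t)=x(\cC)\sum_{j\notin\cC}w_j\big(F(t-T^\circ(a,j))-p\big)^+ .
\]
Call $t$ \emph{early} if $\{j:T^\circ(a,j)\le t\}$ has mass at most $u_*$. Since $\hat T(a)\le t_a$ and $x(A)=o_P(u_*)$, the time $\hat T(a)$ is early whp.

A vertex $j$ contributes to $I(t+\rho)-I(t)$ only if $t+\rho-T^\circ(a,j)>Q(p)$, which forces $T^\circ(a,j)\le t$. By \eqref{eq:F} and $\rho=Q(p)/K^2$, it contributes at most $Cx(\cC)w_j/(sK^2)$. So for early $t$,
\begin{equation}\label{eq:window}
I(t+\rho)-I(t)\le\frac{Cy_0Su_*}{sK^2}=\frac{CN}{sK}\le\frac CK .
\end{equation}
Applying this at the first point $\hat T(a)$ of the Poisson process proves (b).

(c) By symmetry, (a) and (b) hold for $b$, and $\hat T(b)\le t_b$. So \eqref{eq:apart} gives
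\[
T^\circ(a,b)\ge T(a,b)>\hat T(a)+\hat T(b).
\]
In particular $e(a)\ne e(b)$. We claim that whp $T^\circ(a,b)>\hat T(a)+\hat T(b)+\rho$. Condition also on $e(b)$, and put $t=T^\circ(a,b)-\hat T(b)-\rho$. The other entering edges are Poisson with at most their original rates. If the claim fails, then $\hat T(a)\in[t,t+\rho)$. In that case $t$ is early, and an edge other than $e(b)$ arrives from $a$ in this window. By \eqref{eq:window}, this has probability $o(1)$.

On $\{e(a)\ne e(b)\}$, the vertices $a',b'$ are independent samples from $\mu_\cC$. Lemma \ref{lem:C}(c) gives
\[
T(a,b)\le\hat T(a)+\hat T(b)+\rho<T^\circ(a,b).
\]
So the optimal path meets $\cC$. Its part before the first visit to $\cC$ costs at least $\hat T(a)$, and its part after the last visit costs at least $\hat T(b)$. By (b), these parts use $e(a)$ and $e(b)$. The part between them costs at most $\rho<Q(p)$, so it lies in $G(p)$.
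\end{proof}

\subsection{Relating $\cT_n$ to the critical window}\label{sec:approx}
Root $\cT_{n,K}$ at $a'$, or at an independent sample from $\mu_\cC$ if $a'$ is undefined. This gives $\cT_{n,K}$ the correct law.

\begin{prop}\label{prop:approx}
$d_{\rm GHP}(N^{-1}\cdot\cT_n,\,N^{-1}\cdot\cT_{n,K})\to0$ in probability.
\end{prop}

\begin{proof}
Let $\cT'$ be the subtree of $\cT_{n,K}$ formed by the vertices within cost $\rho$ of $a'$. Let $\cB$ be the ball of radius $\hat T(a)+\rho$ around $a$. If an optimal path from $a$ to a vertex of $\cB$ meets $\cC$, it enters through $e(a)$ and then stays in $G(p)$, by Proposition \ref{prop:entry}(b). So $\cT'$ is also a subtree of $\cT_n$, and its vertex set is $\cB\cap\cC$. Glue $\cT_n$ and $\cT_{n,K}$ along $\cT'$. The roots are at distance $o_P(N)$.

\emph{Hausdorff distance.} An optimal path from $a$ to a vertex of $\cB\setminus\cC$ avoids $\cC$. It consists of a path in the ball of radius $\hat T(a)$, at most one further edge, and a path of cost at most $\rho$. The last piece lies in $G(p)$. By Proposition \ref{prop:entry}(a) and Lemma \ref{lem:C}(b), all of $\cB$ is within distance $o_P(N)$ of $\cT'$.

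By Lemma \ref{lem:C}(c), $\mu_\cC(\cT')\to1$ in probability. So whp $x(\cB)>X(y_-)$, where $X$ now refers to Dijkstra's exploration from $a$. Hence $\cB$ contains every vertex with $\xi\le y_-$. By Proposition \ref{prop:late} and \eqref{eq:y0}, all of $\cT_n$ is within $o_P(N)$ of $\cB$, and therefore of $\cT'$. A path in $\cT_{n,K}\setminus\cT'$ is a path of $G(p)$ among the vertices unreached at pressure $y_-$. By Lemma \ref{lem:sub}, all of $\cT_{n,K}$ is also within $o_P(N)$ of $\cT'$. So the Hausdorff distance is $o_P(N)$.

\emph{Covering numbers.} Let $\eps>0$. The Hausdorff bound holds along every sequence $K_n$. So for a large fixed $K_0$ and large $n$, the trees $\cT_{n,K}$ and $\cT_{n,K_0}$ are within Gromov-Hausdorff distance $\eps N$ with probability at least $1-\eps$. The trees $N^{-1}\cdot\cT_{n,K_0}$ converge by Proposition \ref{prop:window} below, whose proof does not use the present result. Hence there is a constant $M$ such that, with probability at least $1-2\eps$, the tree $\cT_{n,K}$ has a partition into $M$ sets of diameter at most $4\eps N$. We choose it as a function of $\cT_{n,K}$.

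\emph{Prokhorov distance.} By Proposition \ref{prop:entry}, all but a proportion $o_P(1)$ of the vertices $z$ of the giant have $z'\in\cT'$ and are within distance $o(N)$ of $z'$ in $\cT_n$. So we may replace the uniform measure by $\sum_em_e\delta_{Z_e}$. Here $m_e$ is the proportion of vertices $z$ with $e(z)=e$, and $Z_e$ is the endpoint of $e$ in $\cC$. Moreover,
\[
\E\sum_em_e^2=\E\,m_{e(a)}=\pr\big(e(a)=e(b)\big)\to0 .
\]
Condition on everything except the $Z_e$ with $e\ne e(a)$. This determines the $m_e$ and $\cT_{n,K}$, and these $Z_e$ are i.i.d.\ with law $\mu_\cC$. By Chebyshev's inequality, the measures $\sum_em_e\delta_{Z_e}$ and $\mu_\cC$ differ by $o_P(1)$ on each of the $M$ sets. Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Existence of the scaling limit}
Now $K$ is fixed. Put $\theta_{n,i}=u_*w_i$, so that $\sum_i\theta_{n,i}^3=1$. The function $t\mapsto(1-e^{-xt})/t$ tends to $x$ as $t\downarrow0$. Hence
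\[
N\psi(xu_*)=\sum_i\theta_{n,i}^2\big(1-e^{-x\theta_{n,i}}\big)\to\Psi(x):=\Big(1-\sum_i\theta_i^3\Big)x+\sum_i\theta_i^2\big(1-e^{-x\theta_i}\big),
\]
and $N(p-1)\to\lambda:=K^{-1}\int_0^K\Psi$. So $G(p)$ lies in the critical window. Heavy-tailed critical components were first shown to converge in \cite{BHS}. We use the general result of Broutin, Duquesne and Wang. They state it as the joint convergence of the excursions of a height process and their pinching times, which implies the following form.

\begin{thm}[{\cite[Section 2]{BDW}}]\label{thm:bdw}
Consider the graph with edge probabilities $1-\exp(-\tilde w_i\tilde w_j/\tilde\ell)$, where $\tilde\ell=\sum_i\tilde w_i$. Let $\mathfrak a_n\to\infty$ and $\mathfrak b_n/\mathfrak a_n\to\infty$. Suppose that $\mathfrak b_n/\mathfrak a_n^2$ converges, $\max_i\tilde w_i=O(\mathfrak a_n)$ and $\mathfrak a_n\mathfrak b_n/\tilde\ell\to1$. Assume the following.
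\begin{enumerate}[\upshape(A)]
\item For all $x\ge0$,
\[
\mathfrak b_n\Big(\frac x{\mathfrak a_n}-\sum_i\frac{\tilde w_i}{\tilde\ell}\big(1-e^{-x\tilde w_i/\mathfrak a_n}\big)\Big)\to-\lambda x+\int_0^x\Psi,
\]
and the reciprocal of the limit is integrable at infinity.
\item Consider the Galton-Watson process with offspring law $\sum_i(\tilde w_i/\tilde\ell)\,{\rm Poi}(\tilde w_i)$ and $\lfloor\mathfrak a_n\rfloor$ ancestors. For some $\delta>0$, it is extinct at generation $\lfloor\delta\mathfrak b_n/\mathfrak a_n\rfloor$ with probability bounded below.
\end{enumerate}
Then the component of largest weight can be written as a spanning tree together with a list of extra edges, so that the following holds. Scale the tree by $\mathfrak a_n/\mathfrak b_n$, give it the normalized weight measure, and mark the endpoints of the extra edges. It converges in distribution, in the marked GHP sense, to a compact $\R$-tree with a measure of full support and finitely many marked pairs. The limit law depends only on $\lambda$ and $\theta$.
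\end{thm}

We apply this with $\tilde w=pw/\nu$, which gives the simple graph underlying $G(p)$, and with $\mathfrak a_n=\|\tilde w\|_3\asymp1/u_*$ and $\mathfrak b_n=N\mathfrak a_n$. Then $\mathfrak a_n\mathfrak b_n/\tilde\ell=p\to1$. The ratio $\mathfrak b_n/\mathfrak a_n^2\asymp S/\|w\|_3^3$ is bounded, so it converges along subsequences, which is enough. The left side of (A) equals $-N(p-1)x+p\int_0^xN\psi(ru_*)\,dr$, and $\Psi(x)\ge cx^\gamma$ for $x\ge1$. So (A) holds. In (B), one ancestor has descendants in generation $h$ with probability $\nu q_{h+1}/p$, where $(q_h)$ is the sequence in the proof of Lemma \ref{lem:arm}. This is $O(u_*)$ for $h\ge2N$, so (B) holds with $\delta=3$.

\begin{prop}\label{prop:window}
For fixed $K$, the trees $N^{-1}\cdot\cT_{n,K}$ converge in distribution in the rooted GHP topology. The limit law depends only on $\theta$, $\sigma$ and $K$.
\end{prop}

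\begin{proof}
By Skorokhod's theorem, assume that the convergence in Theorem \ref{thm:bdw} is almost sure, and condition on the graphs. For large $n$, the number $m$ of extra edges is constant. We verify the two conditions of (M2).

\emph{Sampled distances.} Sample the root and $k$ further points. We may couple the samples so that the scaled distances in the spanning tree among all sampled and marked points converge. The subtree they span consists of a bounded number of segments. Every path of $\cC$ between sampled points is a union of segments and extra edges. Along a subsequence, the combinatorial structure is constant and the scaled length of each segment converges. Call a segment \emph{long} if its limiting length is positive.

Given the graph, the lowest levels of the joined pairs are independent. Their densities on $[0,p]$ are uniformly $1+o(1)$, because $w_1^2/S\le1/N$. Attach the mark $N(q-1)$ to an edge of level $q$. On a segment of limiting length $l$, the marks converge to a Poisson process $\Pi$ of rate $l$ on $(-\infty,\lambda]$. Different segments give independent processes.

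Suppose that $\sigma<\infty$. By Assumption \ref{ass:g}(ii), with \eqref{eq:Q} controlling the very negative marks, the cost of the segment divided by $Q(1)$ converges to
\begin{equation}\label{eq:limitcost}
\sum_{x\in\Pi}e^{\sigma x}.
\end{equation}
For long segments this is positive and has a continuous law. For the other segments and for the extra edges the limit is zero. So different sets of long segments almost surely have different limiting costs.

Suppose that $\sigma=\infty$. The largest marks of the long segments have distinct limits, and the marks of all other edges tend to $-\infty$. By \eqref{eq:Q}, the cost of a long segment is of larger order than the total cost of all segments and extra edges with a smaller largest mark. So two sets of long segments are compared by the largest mark in their symmetric difference.

In both cases, for large $n$, an optimal path uses exactly the long segments of the optimal path in the limiting graph, where the other segments and the extra edges are contracted. The distance in $\cT_{n,K}$ between two vertices is the size of the symmetric difference of their optimal paths from the root. So the sampled distances converge. The description of the limit involves only the limiting marked tree, $\lambda$ and $\sigma$, and does not depend on the subsequence.

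\emph{Measures of balls.} The tree $\cT_{n,K}$ is obtained from the simple graph $\cC$ by deleting at most $m$ edges. Let $\delta>0$ and $\delta'=\delta/(10(m+1))$. Consider a ball of radius $\delta N$ in $\cT_{n,K}$ that is not the whole tree. It contains a path of length $\lfloor\delta N/2\rfloor$ from its centre. Each of the at most $2m$ endpoints of deleted edges is within tree distance $\delta'N$ of at most $2\delta'N+1$ vertices of this path. So some vertex of the path is farther than $\delta'N$ from all of them. The ball of radius $\delta'N$ around that vertex in $\cC$ uses no deleted edge, so it lies in the original ball. It contains the corresponding ball of the spanning tree of Theorem \ref{thm:bdw}. The measure of the latter is bounded below, because the limit is compact and its measure has full support.
\end{proof}

Propositions \ref{prop:approx} and \ref{prop:window}, together with (M1), prove \eqref{eq:ghp}. The limit is an $\R$-tree because it is a limit of trees whose edge lengths tend to zero.

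\subsection{The remaining assertions}

\begin{proof}[Proof of Theorem \ref{thm:tree}(a)]
The hopcount is the distance in $\cT_n$ from the root to a sampled point, so $H_n/N$ converges by \eqref{eq:ghp}. For fixed $K$, \eqref{eq:paths} gives
\[
\E\sum_{i,j}x_ix_j\one\{{\rm dist}_{G(p)}(i,j)\le\delta N\}\le\frac1S\sum_{k\le\delta N}p^k\le(C_K\delta+o(1))u_*^2\qquad(0<\delta\le1).
\]
So the probability that $x(\cC)\ge u_*$ and two independent samples from $\mu_\cC$ are within distance $\delta N$ is at most $C_K\delta+o(1)$.

On the event of Proposition \ref{prop:entry}(c), $H_n\ge{\rm dist}_{G(p)}(a',b')$. Let $n\to\infty$, then $\delta\downarrow0$, and then $K\to\infty$. This shows that $H^{\theta,\sigma}>0$ almost surely. Similarly, let $b_1,b_2$ be independent uniform vertices of the giant. Suppose that Proposition \ref{prop:entry}(c) holds for all three pairs among $a,b_1,b_2$. Then the path of $\cT_n$ from $b_1$ to $b_2$ passes through $b_1'$ and $b_2'$. So two samples from the limiting measure are almost surely distinct, and this measure has no atoms.
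\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}(b)]
For fixed $n$ and $g(x)=e^{\beta x}$, the tree $\cT_n$ equals the MST with probability tending to one as $\beta\to\infty$. So the first claim is \eqref{eq:ghp} for a sequence $\beta_n$ that grows fast enough.

For the second claim we use the model of Section \ref{sec:models}. Let $P$ be the MST path from $a$ to $b$, so that $|P|=O_P(N)$. Removing an edge $e$ of the MST splits it into two parts. Let $\zeta_e$ be the least value of $U_f$ over the other edges $f$ between these parts. We ignore bridges, since a bridge on $P$ lies on every path from $a$ to $b$. Given the graph, the MST and the values $U_f$ outside it, each $U_e$ is uniform on $[0,\zeta_e]$.

Suppose that the optimal path $P'$ differs from $P$, and let $f$ be the most expensive edge of $P'\setminus P$. For each $e\in P\setminus P'$, the path $P'$ crosses the cut of $e$, so $\zeta_e\le U_f$. Optimality gives $g(U_f)\le\sum_{e\in P\setminus P'}g(U_e)$. Hence
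\[
\sum_{e\in P}g(U_e)/g(\zeta_e)\ge1 .
\]
By Assumption \ref{ass:g}(i), this has conditional probability at most $C|P|/(s\min_e\zeta_e)$. If $\zeta_e\le\eps$ for some $e$, there is a cycle on which all values $U$ are at most $\eps$. For small $\eps$ this has probability at most $\sum_{k\ge3}(\nu\eps)^k=O(\eps^3)$. So $1/\min_e\zeta_e=O_P(1)$, and the claim follows from $N/s\to0$.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{thm:tree}(c) and Corollary \ref{cor}]
Let $\sigma_k\to\sigma\in(0,\infty]$. For each $k$, take costs $e^{\beta U}$ with $s/N\to\sigma_k$. Choose $n_k$ so large that the law of $N^{-1}\cdot\cT_{n_k}$ is within $1/k$ of that of $\cT^{\theta,\sigma_k}$, and so that $s/N\to\sigma$ along $(n_k)$. Applying \eqref{eq:ghp} along $(n_k)$ proves Theorem \ref{thm:tree}(c).

In the heavy-tailed case, if $s\le n^\eta$ then $v\asymp s^{-1/(\tau-3)}$. Hence $L=\log(n/s^{1/\eta})+O(1)$. Parts (a) and (b) of the corollary now follow from the two theorems and \eqref{eq:Nheavy}.

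For part (c), let $\sigma_k\downarrow0$, and take $s=\sigma_kN$. Then $L=L_{\sigma_k}+O(1)$, uniformly in $k$. Choose $n_k$ so large that $s\ge k$, that $|\bar s/s-1|\le1/L_{\sigma_k}$, and that the law of $H_{n_k}/s$ is within $1/k$ of that of $H^{\theta,\sigma_k}/\sigma_k$. Then apply Theorem \ref{thm:clt} along $(n_k)$.
\end{proof}

\section{Discussion}\label{sec:disc}

The proof gives a direct description of $\cT^{\theta,\sigma}$. Take the largest continuum critical component with parameters $\theta$ and $\lambda$. Place Poisson points on it, with intensity the length measure times Lebesgue measure on $(-\infty,\lambda]$. Charge $e^{\sigma x}$ for crossing a point with mark $x$, as in \eqref{eq:limitcost}. Form the tree of optimal paths from a typical point, and let $\lambda\to\infty$. Only the costs of edges within $O(1/N)$ of the threshold appear here. This explains why the cost law enters through the single number \eqref{eq:s}.

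By Theorem \ref{thm:tree}(c) and Corollary \ref{cor}(c), the family $(\cT^{\theta,\sigma})_\sigma$ contains uncountably many different laws in the heavy-tailed case. We have not shown that different values of $\sigma$ always give different laws. We have also not studied the dimension of these trees, or the assertion of \cite[Conjecture 8.1]{BS} that the measure is carried by the leaves. Our results concern convergence in distribution. Convergence of the mean hopcount would need additional tail bounds.

The physics conjecture is also made for the configuration model, which we do not treat. There the pressure equation \eqref{eq:volterra} acquires a noise term, because each half-edge has its own level. For $\tau\in(3,4)$ we expect this noise to be negligible and the same limits to appear. Exponents $\tau\le3$ lie outside Assumption \ref{ass:w}.

\appendix

\section{Proof of Lemma \ref{lem:renewal}}\label{sec:app}

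Let $Q_0=Q/Q(1)$. Then $Q_0(1+x/s)\to e^x$. By \eqref{eq:Q}, $Q_0(1+x/s)$ is at most $e^{cx}$ for $x<0$ and at least $e^{cx}$ for $x>0$. For each $r>0$, dominated convergence gives
\[
s\Big(\int_0^\nu e^{-rQ_0(p)}\,dp-1\Big)\to\int_\R\big(e^{-re^x}-\one\{x<0\}\big)\,dx=c_*-\log r ,
\]
where $c_*\in\R$ is a constant. The left side decreases in $r$ and vanishes at $r=Q(1)$. So $Q(1)\to e^{c_*}$. The same change of variables gives
\begin{equation}\label{eq:gamma}
s\int f\,d\Gamma\to\int_0^\infty f(t)e^{-t}\,\frac{dt}t
\end{equation}
for piecewise continuous $f$ with $|f(t)|\le C(t+t^3)$. So the first three moments of $\Gamma$ are asymptotic to $1/s$, $1/s$ and $2/s$. In particular $\bar s/s\to1$.

Let $(Z_k)$ be the random walk with step law $\Gamma$. By the strong Markov property and \eqref{eq:gamma},
\[
\sum_k\Gamma^{*k}([t,t+1])\le\sum_k\pr(Z_k\le1)\le\frac e{1-\E e^{-Z_1}}\le Cs .
\]

For the last claim we follow Stone's proof of the local limit theorem \cite{Sto}. Let $\chi$ be the characteristic function of $\Gamma$, and fix $M\ge1$. By \eqref{eq:gamma}, $\Gamma([0,1/(4M)])\to1$ and $\Gamma([1/(2M),1/M])\ge c_M/s$. With $Z_1'$ an independent copy of $Z_1$, it follows that
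\[
1-|\chi(\omega)|^2=\E\big[1-\cos\omega(Z_1-Z_1')\big]\ge c_M\omega^2/s\qquad(|\omega|\le M).
\]
Let $k=\bar sL+O(s\sqrt L)$. Then $|\chi(\omega/\sqrt L)|^k\le e^{-c_M\omega^2}$ for $|\omega|\le M\sqrt L$. By Lyapunov's theorem, $(Z_k-k/\bar s)/\sqrt L\convd\mathcal N(0,1)$. Let $f$ be integrable and continuous, with a compactly supported Fourier transform. Fourier inversion and dominated convergence give
\[
\sqrt L\,\E f(Z_k-t)-\Phi'\Big(\frac{t-k/\bar s}{\sqrt L}\Big)\int f\to0,
\]
uniformly in $t$ and in such $k$. The indicator of $I$ lies between two such functions whose integrals are arbitrarily close. So the same limit holds for $f=\one_I$. Summing over $k$, for finite $x'<x$,
\[
\frac1s\sum_{k_{x'}<k\le k_x}\Gamma^{*k}(t_n+I)\to|I|\big(\Phi(x)-\Phi(x')\big).
\]

It remains to bound the contribution of $k\notin(k_{-x},k_x]$ for large $x$. By the Markov property, the number of visits of $(Z_k)$ to $t_n+I$ has second moment $O(s^2)$. A visit at such an index requires $Z_{\lfloor k_{-x}\rfloor}\ge t_n+\inf I$ or $Z_{\lfloor k_x\rfloor}\le t_n+\sup I$. By Chebyshev's inequality, this has probability $O(x^{-2})$. By the Cauchy-Schwarz inequality, the contribution is $O(s/x)$. Letting $x\to\infty$ completes the proof. \qed

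\begin{thebibliography}{99}

\bibitem{ADH} R. Abraham, J.-F. Delmas and P. Hoscheit, \emph{A note on the Gromov-Hausdorff-Prokhorov distance between (locally) compact metric measure spaces}, Electron. J. Probab. 18 (2013).

\bibitem{ABGM} L. Addario-Berry, N. Broutin, C. Goldschmidt and G. Miermont, \emph{The scaling limit of the minimum spanning tree of the complete graph}, Ann. Probab. 45 (2017).

\bibitem{ABR} L. Addario-Berry, N. Broutin and B. Reed, \emph{Critical random graphs and the structure of a minimum spanning tree}, Random Structures Algorithms 35 (2009).

\bibitem{AS} L. Addario-Berry and S. Sen, \emph{Geometry of the minimal spanning tree of a random $3$-regular graph}, Probab. Theory Related Fields 180 (2021).

\bibitem{AL} D. Aldous and V. Limic, \emph{The entrance boundary of the multiplicative coalescent}, Electron. J. Probab. 3 (1998).

\bibitem{ALW} S. Athreya, W. L\"ohr and A. Winter, \emph{The gap between Gromov-vague and Gromov-Hausdorff-vague topology}, Stochastic Process. Appl. 126 (2016).

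\bibitem{BK} J. van den Berg and H. Kesten, \emph{Inequalities with applications to percolation and reliability}, J. Appl. Probab. 22 (1985).

\bibitem{BH} S. Bhamidi and R. van der Hofstad, \emph{Weak disorder asymptotics in the stochastic mean-field model of distance}, Ann. Appl. Probab. 22 (2012).

\bibitem{BHH} S. Bhamidi, R. van der Hofstad and G. Hooghiemstra, \emph{Universality for first passage percolation on sparse random graphs}, Ann. Probab. 45 (2017).

\bibitem{BHS} S. Bhamidi, R. van der Hofstad and S. Sen, \emph{The multiplicative coalescent, inhomogeneous continuum random trees, and new universality classes for critical random graphs}, Probab. Theory Related Fields 170 (2018).

\bibitem{BS} S. Bhamidi and S. Sen, \emph{Geometry of the minimal spanning tree in the heavy-tailed regime: new universality classes}, arXiv:2009.10696.

\bibitem{BJR} B. Bollob\'as, S. Janson and O. Riordan, \emph{The phase transition in inhomogeneous random graphs}, Random Structures Algorithms 31 (2007).

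\bibitem{BBCHS} L. A. Braunstein, S. V. Buldyrev, R. Cohen, S. Havlin and H. E. Stanley, \emph{Optimal paths in disordered complex networks}, Phys. Rev. Lett. 91 (2003), 168701.

\bibitem{Review} L. A. Braunstein et al., \emph{Optimal path and minimal spanning trees in random weighted networks}, Internat. J. Bifur. Chaos 17 (2007); arXiv:cond-mat/0606338.

\bibitem{BDW} N. Broutin, T. Duquesne and M. Wang, \emph{Limits of multiplicative inhomogeneous random graphs and L\'evy trees: limit theorems}, Probab. Theory Related Fields 181 (2021); arXiv:2002.02769.

\bibitem{CLHS} Y. Chen, E. L\'opez, S. Havlin and H. E. Stanley, \emph{Universal behavior of optimal paths in weighted networks with general disorder}, Phys. Rev. Lett. 96 (2006); arXiv:cond-mat/0508759.

\bibitem{EGHN1} M. Eckhoff, J. Goodman, R. van der Hofstad and F. R. Nardi, \emph{Long paths in first passage percolation on the complete graph I. Local PWIT dynamics}, Electron. J. Probab. 25 (2020).

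\bibitem{EGHN2} M. Eckhoff, J. Goodman, R. van der Hofstad and F. R. Nardi, \emph{Long paths in first passage percolation on the complete graph II. Global branching dynamics}, J. Stat. Phys. 181 (2020); arXiv:1512.06145.

\bibitem{Jan} S. Janson, \emph{Asymptotic equivalence and contiguity of some random graphs}, Random Structures Algorithms 36 (2010).

\bibitem{KBBHS} T. Kalisky, L. A. Braunstein, S. V. Buldyrev, S. Havlin and H. E. Stanley, \emph{Scaling of optimal-path-lengths distribution in complex networks}, Phys. Rev. E 72 (2005); arXiv:cond-mat/0508039.

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{Luc} T. {\L}uczak, \emph{Component behavior near the critical point of the random graph process}, Random Structures Algorithms 1 (1990).

\bibitem{Saf} O. Safsafi, \emph{The diameter of the minimum spanning tree of the complete graph with inhomogeneous random weights}, arXiv:2012.01664.

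\bibitem{Sel} T. Sellke, \emph{On the asymptotic distribution of the size of a stochastic epidemic}, J. Appl. Probab. 20 (1983).

\bibitem{SKBBHS} S. Sreenivasan, T. Kalisky, L. A. Braunstein, S. V. Buldyrev, S. Havlin and H. E. Stanley, \emph{Effect of disorder strength on optimal paths in complex networks}, Phys. Rev. E 70 (2004), 046133.

\bibitem{Sto} C. Stone, \emph{A local limit theorem for nonlattice multi-dimensional distribution functions}, Ann. Math. Statist. 36 (1965).

\end{thebibliography}

\end{document}
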